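\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\K}{\mathbb K}
\newcommand{\G}{\mathbb G}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{Sampling discretization in $L_p$, $0<p<2$, with linearly many points in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For $0<p<2$ we give a randomized polynomial-time algorithm that discretizes the $L_p$ norm on any $N$-dimensional subspace, with accuracy $\ep$, by $O_{p,\ep}(N)$ weighted points. The proof reduces the $L_p$ analogue of Weaver's problem to the Lov\'asz local lemma.
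\end{abstract}

\section{Introduction}

Let $\mu$ be a probability measure on a set $\Omega$, and write $\|f\|_p^p=\int_\Omega|f|^p\,d\mu$. Let $X_N$ be an $N$-dimensional space of real or complex functions on $\Omega$. The problem of {\it sampling discretization} asks for few points $\xi^1,\dots,\xi^m\in\Omega$ and weights $\lambda_j>0$ such that
\begin{equation}\label{MZ}
(1-\ep)\|f\|_p^p\le\sum_{j=1}^m\lambda_j|f(\xi^j)|^p\le(1+\ep)\|f\|_p^p,\qquad f\in X_N.
\end{equation}
At least $N$ points are needed; see \cite{DKT} for a survey. For $p=2$, Limonova and Temlyakov \cite{LT} obtained two-sided bounds with $O(N)$ points from the solution of the Kadison--Singer problem \cite{MSS}. If general weights are allowed, such points can be found in polynomial time \cite{BSS}. For $p<2$ the existence of $O(N)$ points was established only in 2026. All efficient algorithms known to us for this range still use at least of order $N\log N$ points. We remove the logarithm.

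We take $\Omega$ to be a finite set $\Omega_M=\{x^j\}_{j=1}^M$. The input consists of the masses of the points and the values of a basis of $X_N$. We count arithmetic operations, comparisons, evaluations of $t\mapsto t^{1/p}$, and random bits. For $p=1$ and rational data, all numbers that occur are rational and of polynomial length, so the algorithms are also polynomial in the bit model.

As in \cite{LT}, we treat (I) equal weights and (II) general weights. The results are stated in Subsection \ref{Ia}, and earlier work is discussed in Subsections \ref{Ib} and \ref{Ic}. Section \ref{A} contains the main lemma, and Section \ref{B} derives the theorems from it.

\subsection{Main results}\label{Ia}

{\bf I. Equal weights.} Following \cite{LT}, we say that $X_N$ satisfies {\it Condition E} with constant $t$ if an $L_2(\mu)$-orthonormal basis of $X_N$ obeys $\sum_{i=1}^N|u_i(x)|^2\le Nt^2$ on $\Omega$. The first theorem is an algorithmic $L_p$ form of the splitting theorem of \cite{MSS}.

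\begin{Theorem}\label{T1}
Let $a\ge2$ be an integer. There are constants $C(a),b(a)>0$ and a randomized algorithm with the following property. Let $\mu$ be uniform on $\Omega_M$, and let $X_N$ satisfy Condition E with constant $t$. In expected time $C(a)M^{O(1)}$ the algorithm finds a partition $\Omega_M=S_1\cup S_2$ such that, with probability at least $1-1/M$,
$$
\Big|\frac2M\sum_{x\in S_k}|f(x)|^p-\|f\|_p^p\Big|\le C(a)\Big(\frac{t^2N}{M}\Big)^{b(a)}\|f\|_p^p
$$
for $k=1,2$, all $f\in X_N$ and all $p\in[2/a,\,2-2/a]$.
\end{Theorem}

{\bf II. General weights.} Our principal result needs no assumption on the subspace or the measure.

\begin{Theorem}\label{T2}
Let $0<p<2$. There are a constant $C(p)$ and a randomized algorithm with the following property. Given $\ep\in(0,1)$ and an $N$-dimensional subspace $X_N$ of the real or complex space $L_p(\Omega_M,\mu)$, it finds in expected time $C(p)M^{O(1)}$
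$$
m\le C(p)\,\ep^{-C(p)}N
$$
points and positive weights that satisfy \eqref{MZ} with probability at least $1-1/(10N)$.
\end{Theorem}

In both theorems the exponent $O(1)$ is an absolute constant.

\medskip

{\bf Novelty and impact.} For fixed $p$ and $\ep$, Theorem \ref{T2} gives the optimal order of $m$. To our knowledge it is the first polynomial-time algorithm to do so for any $p<2$. Thus linear-size $\ell_p$ sparsifiers, and almost isometric embeddings of subspaces of $\ell_p^M$ into $\ell_p^{O(N)}$, can be computed efficiently. Corollary \ref{Cz} gives the consequences for zonotopes and regression.

The proof uses neither the recent existence theorems nor \cite{MSS}. It shows that the obstructions to a good partition are local: a partition is good once it balances a family of sets in which each point lies in few sets of each size. Only sets of logarithmic size have to be checked.

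The result has three limitations. The power of $1/\ep$ is far from the optimal one. The algorithm is of Monte Carlo type. For equal weights we obtain only one splitting step. See Remark \ref{Rlim}.

\subsection{Historical comments on existence}\label{Ib}

For $p<2$, bounds of the form $m\le C(p,\ep)N(\log N)^{C}$ go back to the theory of embeddings of subspaces of $L_p$: see Bourgain, Lindenstrauss and Milman \cite{BLM}, Talagrand \cite{Ta1,Ta2}, and Schechtman and Zvavitch \cite{SZ}. Dai and Kosov \cite{DK1} recently refined these probabilistic estimates.

Reis and Rothvoss \cite{RR} proved that linearly many points suffice for $p=1$. Dai and Kosov \cite{DK2} then obtained $m\le C(p-1)^{-2}\ep^{-2}N$ for $1<p<2$. Equal weights and the whole range $0<p\le2$ are treated in \cite{Sim}. These are existence theorems, and we know of no polynomial-time implementation of their proofs.

\subsection{Historical comments on algorithms}\label{Ic}

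For $p=2$, the algorithm of Batson, Spielman and Srivastava \cite{BSS} finds $O(\ep^{-2}N)$ weighted points. Ezeunala and Jiang \cite{EJ} recently made the Kadison--Singer splitting algorithmic. For $p<2$ the standard method is independent sampling by Lewis weights, due to Cohen and Peng \cite{CP}. By the coupon collector effect, independent sampling needs $N\log N$ points already for $X_N=\ell_p^N$.

Our argument borrows several ideas.
\begin{itemize}
\item Bilu and Linial \cite{BL} applied the local lemma to connected sets in order to sign graphs of bounded degree.
\item Bourgain and Tzafriri \cite{BT} showed that random partitions work for $p=2$ when all matrix entries are very small.
\item Passing to a minimal counterexample with a slowly varying slack, in order to obtain weak expansion, is modelled on Koml\'os and Szemer\'edi \cite{KS}.
\item We use Maurey's empirical method \cite{Pi}, a discrete form of the Lewis change of density \cite{Le}, and repeated halving as in \cite{NOU,LT}.
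\end{itemize}
The main new ingredient is Lemma \ref{Lcode}, which encodes a minimal counterexample at a cost that does not depend on $M$.

\section{Main lemma}\label{A}

We rely on the algorithmic local lemma. Let $\mathcal A$ be a finite family of events, each determined by some of finitely many independent random variables. For any such event $A$, let $\Gamma(A)$ be the set of other events in $\mathcal A$ that share a variable with $A$. The {\it resampling algorithm} draws all the variables and then, as long as some event of $\mathcal A$ holds, redraws the variables of one such event.

\begin{Theorem}[\cite{MT,HSS}]\label{LLL}
Suppose that numbers $q(A)\in(0,1)$ satisfy
$$
\PP(A)\le q(A)\prod_{B\in\Gamma(A)}(1-q(B)),\qquad A\in\mathcal A.
$$
Then the expected number of resamplings is at most $\sum_{A\in\mathcal A}q(A)/(1-q(A))$. Any further event $A'$ determined by the same variables holds for the output with probability at most $\PP(A')\prod_{B\in\Gamma(A')}(1-q(B))^{-1}$.
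\end{Theorem}

Let $\K$ be $\mathbb R$ or $\mathbb C$, and let $\|\cdot\|$ be the Euclidean norm on $\K^M$. Fix an integer $a\ge2$ and put
$$
\varphi(r)=\min\{(r-1)_+,1\},\qquad \omega(\zeta)=\min\{|\zeta|^{1/a},\,|\zeta|^{2-1/a}\}.
$$

\begin{Lemma}[Main lemma]\label{Main}
Let $\theta\le\theta_0(a)$ be a power of $1/2$. Let $P\ne0$ be an orthogonal projection on $\K^M$ with $P_{jj}\le\theta^{2880a^3}$ for all $j$. In expected time $C(a)M^{O(1)}$ one can find signs $s\in\{\pm1\}^M$ such that, with probability at least $1-1/M$,
\begin{equation}\label{main}
\Big|\sum_js_j\varphi(|y_j|)\Big|\le5\theta\sum_j\omega(y_j)\qquad\text{whenever } Py=y.
\end{equation}
\end{Lemma}

\begin{Corollary}\label{Cp}
Let $b=1/(2880a^3)$, and let $P\neq0$ be an orthogonal projection with $P_{jj}\le\kappa$ for all $j$. In the same time and with the same probability, one can find signs such that
$$
\Big|\sum_js_j|y_j|^p\Big|\le C(a)\kappa^b\sum_j|y_j|^p\qquad\text{whenever } Py=y,\quad \tfrac2a\le p\le2-\tfrac2a.
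$$
\end{Corollary}

\begin{proof}
We may assume that $\kappa$ is small, since otherwise any signs will do. Choose $\theta$ with $\kappa^b\le\theta<2\kappa^b$. Apply \eqref{main} to $y/\tau$ and integrate against $\tau^{p-1}d\tau$ over $(0,\infty)$. Since
$$
\int_0^\infty\varphi(r)r^{-p-1}dr\ge\frac18,\qquad
\int_0^\infty\omega(r)r^{-p-1}dr=\frac1{2-1/a-p}+\frac1{p-1/a}\le2a,
$$
we obtain the inequality with the factor $80a\theta$.
\end{proof}

The rest of this section proves Lemma \ref{Main}. Constants $C$ depend only on $a$, and $\theta$ is always assumed small enough in terms of $a$. Put
$$
Q=\theta^{-12a},\qquad \sigma_0=Q^{80a},\qquad c=\frac1{10a}.
$$
Then $Q$ and $\sigma_0$ are powers of two, and the hypothesis reads
\begin{equation}\label{diag}
\sum_l|P_{jl}|^2=P_{jj}\le\sigma_0^{-3a}.
\end{equation}

Let $\G$ be $\mathbb Z$ in the real case and $\mathbb Z+i\mathbb Z$ in the complex case. For $z\in\G^M$ with support $T$, and for $S\subset T$, define
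$$
w_j=\lceil|z_j|^{1/a}\rceil,\qquad W(S)=\sum_{j\in S}w_j,\qquad W=W(T).
$$
We write $z_S$ for the vector that agrees with $z$ on $S$ and vanishes elsewhere. Note that
\begin{equation}\label{l1}
|S|\le W(S),\qquad \sum_{j\in S}|z_j|\le W(S)^a.
\end{equation}

\begin{Definition}
A vector $z\in\G^M$ is {\rm cohesive} if $W\ge2\sigma_0$, $\|z-Pz\|^2\le Q^2W$, and
\begin{equation}\label{coh}
|\langle Pz_{T\setminus S},z_S\rangle|\ge Q^{-2}W(S)^{9/10}\quad\text{for all } S\subset T \text{ with } W(S)\le W/2.
\end{equation}
\end{Definition}

We shall see that a minimal counterexample to a discrete form of \eqref{main} is cohesive. The next three lemmas show that a cohesive vector can be approximately described by few bits.

For $\sigma\ge\sigma_0$, let $G_\sigma$ be the graph on $\{1,\dots,M\}$ in which distinct $i,l$ are adjacent if $|P_{il}|\ge\sigma^{-5a}$. By \eqref{diag}, its degrees are at most $\sigma^{10a}$. Put
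$$
R_\sigma=\lceil\sigma^{1-c}\rceil,\qquad h_i=h_i(z,\sigma)=\sum_{l:\ |P_{il}|<\sigma^{-5a}}P_{il}z_l.
$$

\begin{Lemma}\label{Lball}
Let $z$ be cohesive, $\sigma_0\le\sigma\le W/2$, and $j\in T$. Let $B$ be the ball of radius $R_\sigma$ about $j$ in the subgraph of $G_\sigma$ induced on $T$. Then either $W(B)>\sigma$, or $|h_i|\ge\sigma^{-2a}$ for some $i\in B$.

In particular, any two points of $T$ are within distance $2R_{W/2}$ in $G_{W/2}$.
\end{Lemma}

\begin{proof}
Suppose that $W(B)\le\sigma$ and that $|h_i|<\sigma^{-2a}$ on $B$. For $S\subset B$, consider
$$
\langle Pz_{T\setminus S},z_S\rangle=\sum_{i\in S}\ \sum_{l\in T\setminus S}\bar z_iP_{il}z_l.
$$
The non-adjacent pairs contribute $\sum_{i\in S}\bar z_ih_i$ minus the sum of $\bar z_iP_{il}z_l$ over $i,l\in S$ with $|P_{il}|<\sigma^{-5a}$. By \eqref{l1}, this contribution has modulus at most
$$
\sigma^a\sigma^{-2a}+\sigma^{2a}\sigma^{-5a}\le2\sigma^{-a}.
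$$

Write $R=R_\sigma$, and let $L_0,\dots,L_R$ be the spheres about $j$ that make up $B$. If $L_R$ is empty, take $S=B$. There are then no adjacent pairs, and $2\sigma^{-a}<Q^{-2}$ contradicts \eqref{coh}.

Otherwise all the spheres are nonempty. By averaging, there is $r$ with $R/2\le r<R$ and
$$
W(L_r\cup L_{r+1})\le5\sigma/R\le5\sigma^c.
$$
Take $S=L_0\cup\dots\cup L_r$. Every adjacent pair has $i\in L_r$ and $l\in L_{r+1}$, so these pairs contribute at most $(5\sigma^c)^{2a}=25^a\sigma^{1/5}$. The right side of \eqref{coh} is at least $Q^{-2}(R/2)^{9/10}\ge\sigma^{1/2}$, because $c\le1/20$ and $\sigma\ge Q^{160}$. This is again a contradiction.

For $\sigma=W/2$ we have $|h_i|\le\sigma^{-5a}(2\sigma)^a<\sigma^{-2a}$ for all $i$. Hence every ball $B$ has weight greater than $W/2$, and any two such balls intersect.
\end{proof}

A {\it $\sigma$-sample} of $z$ is a random set $J\subset T$ that contains each $j$ independently with probability $\pi_j=\min\{1,w_j/\sigma\}$. With it we associate the vector $\hat z$ equal to $z_j/\pi_j$ on $J$ and to zero elsewhere. Then $\E\hat z=z$ and $\E|J|\le W/\sigma$. By independence and \eqref{diag},
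\begin{equation}\label{var}
\E\|P(\hat z-z)\|^2\le\sum_{j\in T:\ w_j<\sigma}P_{jj}\frac{|z_j|^2}{\pi_j}\le\sigma_0^{-3a}\sigma^{2a}W.
\end{equation}

Take $24$ independent $\sigma$-samples. Let $Z$ be the union, over these samples, of the sets
$$
J\cup\{i:\ |(P\hat z)_i|\ge\sigma^{-2a}/2\}.
$$
The {\it predicted set} $U$ consists of all vertices within distance $R_\sigma+1$ of $Z$ in $G_\sigma$. It can be computed from $P$, $\sigma$, the samples, and the values of $z$ on the samples.

\begin{Lemma}\label{Lpred}
Let $z$ be cohesive and $\sigma_0\le\sigma\le W/2$. Then $\PP(j\notin U)\le1/4$ for every $j\in T$, and
$$
\E|U|\le\Lambda(\sigma)\frac W\sigma,\qquad\text{where}\quad \Lambda(\sigma)=\exp\big(C\sigma^{1-c}\log\sigma\big).
$$
\end{Lemma}

\begin{proof}
Put $\tau=\sigma^{-2a}$. For one sample, at most $4\tau^{-2}\|P\hat z-z\|^2$ indices $i\notin T$ satisfy $|(P\hat z)_i|\ge\tau/2$. The bound $\|z-Pz\|^2\le Q^2W$ and \eqref{var} therefore give $\E|Z|\le\sigma^{7a}W$. Also $|U|\le(1+\sigma^{10a})^{R_\sigma+1}|Z|$. This proves the estimate for $\E|U|$.

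Since $(15/16)^{24}<1/4$, it remains to show that a single sample puts $j$ into $U$ with probability at least $1/16$. Let $B$ be the ball from Lemma \ref{Lball}. If $W(B)>\sigma$, then $\sum_{l\in B}\pi_l\ge1$, so $J$ meets $B$ with probability at least $1-e^{-1}$.

Otherwise $|h_i|\ge\tau$ for some $i\in B$. Define
$$
\hat h=\sum_{l:\ |P_{il}|<\sigma^{-5a}}P_{il}\hat z_l,\qquad
X=\operatorname{Re}\Big(\frac{\bar h_i}{|h_i|}(\hat h-h_i)\Big).
$$
The variable $X$ is a sum of independent centered terms. Those with $w_l\ge\sigma$ vanish, and the others have modulus at most $\sigma^{-5a}\sigma^{a+1}\le\tau/10$. Let $v=\E X^2$.

If $v\le\tau^2/8$, Chebyshev's inequality gives $\PP(X\ge-\tau/2)\ge1/2$. If $v>\tau^2/8$, then
$$
\E X^4\le3v^2+(\tau/10)^2v\le4v^2.
$$
H\"older's inequality then gives $\E X_+=\frac12\E|X|\ge\sqrt v/4$, and hence $\PP(X>0)\ge(\E X_+)^2/v\ge1/16$. In both cases $|\hat h|\ge\tau/2$ with probability at least $1/16$.

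Suppose this happens. If some $l\in J$ has $|P_{il}|\ge\sigma^{-5a}$, then $i$ equals or is adjacent to a point of $Z$. If there is no such $l$, then $(P\hat z)_i=\hat h$, so $i\in Z$. Either way $j\in U$.
\end{proof}

We use two elementary self-delimiting codes. A positive integer $g$ is written with at most $1+2\log_2g$ bits. A subset $J$ of a known ordered set $U$ is written by giving $|J|+1$ and the successive gaps between the positions of its elements. The gaps sum to at most $|U|$, and $\log g\le\log\Lambda+g/\Lambda$. So for every $\Lambda\ge2$ the subset costs at most
\begin{equation}\label{gap}
C\big(1+|J|\log\Lambda+|U|/\Lambda\big)\quad\text{bits}.
\end{equation}

\begin{Lemma}\label{Lcode}
There is a deterministic decoder, depending only on $P$, $a$ and $\theta$, that receives an index $i$, called the root, and a binary string. It runs in time polynomial in $M$ and the length of the string, and it either rejects or outputs a vector. For every cohesive $z$ there is $x\in\K^M$ such that
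\begin{enumerate}
\item[(i)] $\|x-Pz\|^2\le3\sigma_0^{-a}W$;
\item[(ii)] for every root $i\in T$, some self-delimiting string of length at most $W/Q^4$ is decoded as $x$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Define $k_0<k_1$ by $2^{k_0}=\sigma_0$ and $2^{k_1}\le W<2^{k_1+1}$. For each $k$ with $k_0\le k<k_1$, draw $24$ samples with $\sigma=2^k$, all independent, and let $U_k$ be their predicted set.

Let $U_{k_1}$ be the ball of radius $2R_{W/2}$ about the root in $G_{W/2}$. It contains $T$ by Lemma \ref{Lball}. Put $\Lambda_k=\Lambda(2^k)$. After enlarging the constant in $\Lambda$, we have $|U_{k_1}|\le\Lambda_{k_1}$ for every root. Consequently
$$
\E|U_k|\le\Lambda_kW2^{-k},\qquad k_0\le k\le k_1.
$$

The string begins with the integer $W$, from which the decoder computes $U_{k_1}$. It then describes the samples for $k=k_1-1,k_1-2,\dots,k_0$, in this order. A sample $J$ of level $k$ is divided into parts $J^{(k')}$, $k<k'\le k_1$: a point $j$ goes to the part with the smallest $k'>k$ for which $j\in U_{k'}$. Each part is written as a subset of $U_{k'}$, a set the decoder already knows. The values $z_j$, $j\in J$, follow, at $C\log(2w_j)$ bits each.

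After reading level $k$, the decoder computes $U_k$. Its output is $x=P\hat z$, where $\hat z$ belongs to the first sample of level $k_0$. It rejects strings that cannot be read in this way.

We now bound the expected length. Different levels are independent, so Lemma \ref{Lpred} gives
$$
\E|J^{(k')}|\le W2^{-k}\,4^{-(k'-k-1)}.
$$
Since $\log(2w)/w$ decreases for $w\ge2$, we also have $\sum_j\pi_j\log(2w_j)\le CWk2^{-k}$. Apply \eqref{gap} with $\Lambda=\Lambda_{k'}$, and note that $1\le W2^{-k'}$. The expected cost of one sample of level $k$ is at most
$$
C\sum_{k'>k}\Big(W2^{-k}4^{k-k'}\,k'2^{(1-c)k'}+W2^{-k'}\Big)+CWk2^{-k}\le CWk2^{-ck}.
$$
We have $2^{ck_0}=Q^8$ and $W\ge\sigma_0$. Summing over the levels bounds the expected total length by
$$
C\log W+CWk_0Q^{-8}\le\frac{W}{3Q^4}.
$$

The parts $J^{(k')}$ and the vector $x$ do not depend on the root. If we replace $|U_{k_1}|$ by $\Lambda_{k_1}$ in \eqref{gap}, we obtain one random variable that bounds the length for all roots in $T$ and has the above bound on its expectation. By \eqref{var}, $\E\|x-Pz\|^2\le\sigma_0^{-a}W$. Markov's inequality yields an outcome for which (i) and (ii) both hold.
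\end{proof}

\begin{proof}[Proof of Lemma \ref{Main}]
{\bf Step 1. The algorithm.} Extend the decoder so that it outputs a set. After computing $x$, it orders the indices by decreasing $|x_j|$, breaking ties by index. It reads a positive integer and takes the initial segment of that length. It then reads a subset of this segment and deletes it.

For $Q^2\le n\le M$, let $\mathcal S_n$ be the family of nonempty sets $S$ with $|S|\le n$ that have the following property: for every root $i\in S$, some string of length at most $\theta^3n$ is decoded as $S$. Each index belongs to at most $2^{\theta^3n+1}\le e^{\theta^3n}$ members of $\mathcal S_n$.

For independent uniform signs and $S\in\mathcal S_n$, put
$$
A_{S,n}=\Big\{\Big|\sum_{j\in S}s_j\Big|\ge\frac{\theta n}2\Big\},\qquad q(A_{S,n})=e^{-\theta^2n/20}.
$$
Hoeffding's inequality gives $\PP(A_{S,n})\le2e^{-\theta^2n/8}$. For each $i$, the sum of $q$ over the events involving $s_i$ is at most
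$$
\sum_{n\ge Q^2}e^{-\theta^2n/25}\le\sum_{n\ge Q^2}e^{-\theta^2n/50}\le\frac{\theta^2}{100}.
$$
It follows that $\prod(1-q(B))\ge e^{-\theta^2n/50}$, where $B$ runs over all events that share a variable with $A_{S,n}$. Thus the whole family satisfies the hypothesis of Theorem \ref{LLL}.

Put $L=\lceil\log_2M\rceil$ and $n_1=100\theta^{-2}L$. Run the resampling algorithm only on the events with $n\le n_1$. Their strings have length at most $100\theta L\le L$. We can therefore list these events by decoding at most $4M$ strings for each root. The expected number of resamplings is at most $M$, so the expected time is polynomial.

By the last assertion of Theorem \ref{LLL}, an event $A$ with $n>n_1$ holds for the output with probability at most $q(A)$. These probabilities sum to at most
$$
M\sum_{n>n_1,\ n\ge Q^2}e^{-\theta^2n/25}\le Me^{-2L}\sum_{n\ge Q^2}e^{-\theta^2n/50}\le\frac1M.
$$
It remains to prove \eqref{main} for every sign vector $s$ that avoids all the events $A_{S,n}$. Fix such a vector.

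\medskip

{\bf Step 2. An inequality on the lattice.} For $z\in\G^M$, let $n(z)$ be the number of indices with $|z_j|>Q/2$, and put
$$
V(z)=\sum_js_j\varphi(|z_j|/Q)-\theta n(z)-\theta^{-6}Q^{-2}\|z-Pz\|^2.
$$
Let $g(t)=2t-t^{9/10}$, so that $t\le g(t)\le2t$ for integers $t\ge0$. We claim that
\begin{equation}\label{lat}
V(z)\le Q^{-3}g(W)\qquad\text{for all } z\in\G^M.
\end{equation}
Suppose not. Take a counterexample $z$ with support of the smallest size, and put $n=n(z)$. Then $z\ne0$. The first sum in $V(z)$ is at most $n$, so
\begin{equation}\label{viol}
\sum_js_j\varphi(|z_j|/Q)>\theta n,\qquad W<Q^3n,\qquad \|z-Pz\|^2<\theta^6Q^2n.
\end{equation}

We check that $z$ is cohesive. Since $n\le W$, we have $\|z-Pz\|^2\le Q^2W$.

If $W<2\sigma_0$, then \eqref{diag} and \eqref{l1} give $\|Pz\|\le\sigma_0^{-3a/2}W^a\le1$. This is incompatible with $\|z\|\ge Q\sqrt n/2$, $\|z-Pz\|<\theta^3Q\sqrt n$ and $n\ge1$. Hence $W\ge2\sigma_0$, and in particular $Q^2\le n\le M$.

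Now let $S\subset T$ have weight $v=W(S)$ with $0<v\le W/2$. Since $\|z-Pz\|^2=\|z\|^2-\langle Pz,z\rangle$,
$$
V(z)=V(z_S)+V(z_{T\setminus S})+2\theta^{-6}Q^{-2}\operatorname{Re}\langle Pz_{T\setminus S},z_S\rangle.
$$
By minimality, both $z_S$ and $z_{T\setminus S}$ satisfy \eqref{lat}. Moreover,
$$
g(W)-g(v)-g(W-v)\ge v^{9/10}-vW^{-1/10}\ge v^{9/10}/15.
$$
Therefore
$$
\operatorname{Re}\langle Pz_{T\setminus S},z_S\rangle\ge\frac{\theta^6}{30Q}\,v^{9/10}\ge Q^{-2}v^{9/10},
$$
which proves \eqref{coh}.

Let $x$ be the vector given by Lemma \ref{Lcode}. By (i) and \eqref{viol}, $\|x-z\|^2\le4\theta^6Q^2n$. Call $j$ {\it bad} if $|x_j-z_j|>\theta Q/4$, and {\it good} otherwise. There are at most $64\theta^4n$ bad indices. For good $j$, the numbers $\varphi(|x_j|/Q)$ and $\varphi(|z_j|/Q)$ differ by at most $\theta/4$, and both vanish unless $|z_j|>Q/2$. Hence
$$
\sum_{j\text{ good}}s_j\varphi(|x_j|/Q)\ge\theta n-64\theta^4n-\frac{\theta n}4\ge\frac{\theta n}2.
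$$
Since $\varphi(r)=\int_1^2\mathbf 1_{\{r>u\}}du$, there is $u\in[1,2]$ such that the set
$$
S^*=\{j\text{ good}:\ |x_j|>uQ\}
$$
satisfies $\sum_{j\in S^*}s_j\ge\theta n/2$. Every $j\in S^*$ has $|z_j|>Q/2$, so $S^*\subset T$ and $|S^*|\le n$.

The set $S^*$ is obtained from an initial segment of length at most $2n$ by deleting at most $64\theta^4n$ indices. Use Lemma \ref{Lcode}(ii), and \eqref{gap} with $\Lambda=\theta^{-4}$. For every root in $S^*$, this set has a code of length at most
$$
\frac nQ+C\log n+C\theta^4\log(1/\theta)\,n\le\theta^3n.
$$
Thus $S^*\in\mathcal S_n$ and the event $A_{S^*,n}$ holds, contrary to the choice of $s$. This proves \eqref{lat}. The same argument applies to $-s$.

\medskip

{\bf Step 3. Rounding.} Let $Py=y$ and put $\Sigma=\sum_j\omega(y_j/Q)$. Round the real and imaginary parts of each $y_j$ towards zero, obtaining $z\in\G^M$. Then $|z_j|\le|y_j|$ and $|y_j-z_j|\le\min\{|y_j|,\sqrt2\}$. The definition of $\omega$ gives
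$$
n(z)\le4\Sigma,\qquad W\le2\sum_{|y_j|\ge1}|y_j|^{1/a}\le2Q^2\Sigma,
$$
$$
\|z-Pz\|^2\le\|z-y\|^2\le2\sum_j\min\{|y_j|^2,1\}\le2Q^{2-1/a}\Sigma=2\theta^{12}Q^2\Sigma,
$$
$$
\sum_j\big|\varphi(|y_j|/Q)-\varphi(|z_j|/Q)\big|\le\frac2Q\,\#\{j:|y_j|>Q\}\le\frac{2\Sigma}Q.
$$
Inserting these bounds into \eqref{lat}, for $s$ and for $-s$, we obtain
$$
\Big|\sum_js_j\varphi(|y_j|/Q)\Big|\le\Big(4\theta+2\theta^6+\frac6Q\Big)\Sigma\le5\theta\Sigma.
$$
Replacing $y$ by $Qy$ gives \eqref{main}.
\end{proof}

\section{Application to discretization}\label{B}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $P$ be the orthogonal projection onto the space of vectors $(f(x^j))_{j=1}^M$, $f\in X_N$. By Condition E,
$$
P_{jj}=\frac1M\sum_{i=1}^N|u_i(x^j)|^2\le\frac{t^2N}M.
$$
Apply Corollary \ref{Cp}, and let $S_1$ and $S_2$ be the two sign classes. It remains to note that
$$
2\sum_{x\in S_k}|f(x)|^p-\sum_{j=1}^M|f(x^j)|^p=\pm\sum_{j=1}^Ms_j|f(x^j)|^p.\qedhere
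$$
\end{proof}

To dispense with Condition E, we divide heavy rows into copies. Replacing a row $v$ of a matrix $A$ by $r$ copies of $r^{-1/p}v$ does not change the function $F(x)=\sum_j|(Ax)_j|^p$. The following lemma is a discrete version of the change of density in \cite{Le}.

\begin{Lemma}\label{Lsplit}
Let $0<p<2$, and let $A$ be an $m\times N$ matrix of rank $N$. In polynomial time one can divide its rows into copies, as above, so that the new matrix has at most $1.1m$ rows and the orthogonal projection onto its range has all diagonal entries at most $\kappa=10\cdot4^{1/p}N/m$.
\end{Lemma}

\begin{proof}
Suppose that the row $v_j$ is divided into $r_j$ copies. The diagonal entry belonging to each of these copies is
$$
d_j=r_j^{-2/p}\,v_jH^{-1}v_j^*,\qquad\text{where}\quad H=\sum_lr_l^{1-2/p}v_l^*v_l,
$$
and $\sum_jr_jd_j=N$. Start with all $r_j=1$. As long as some $d_j$ exceeds $\kappa$, increase that $r_j$ by one.

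Since $p<2$, the matrix $H$ only decreases during this process. Hence $d_j>4^{-1/p}\kappa$ immediately after $r_j$ is increased, and $d_j$ does not decrease until $r_j$ is increased again. At all times, therefore,
$$
\sum_{j:\ r_j>1}r_j\le4^{1/p}N/\kappa=m/10.
$$
The process stops after at most $m/10$ steps.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Choose $a$ with $p\in[2/a,2-2/a]$, and let $b$ be as in Corollary \ref{Cp}. Take a basis $u_1,\dots,u_N$ of $X_N$ and start with the matrix whose rows are
$$
\mu(x^j)^{1/p}\big(u_1(x^j),\dots,u_N(x^j)\big),\qquad j=1,\dots,M.
$$
For this matrix $F(x)=\|\sum_ix_iu_i\|_p^p$. Put $m_*=C_1\ep^{-1/b}N$, where $C_1=C_1(p)\ge30$ is large.

While the current matrix has $m>m_*$ rows, do the following. Apply Lemma \ref{Lsplit}. Apply Corollary \ref{Cp} to the projection onto the range of the resulting matrix. Keep the smaller sign class and multiply its rows by $2^{1/p}$. If the rank drops, stop; this can happen only when the conclusion of Corollary \ref{Cp} fails.

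Each round leaves at most $0.55m$ rows. With probability at least $1-1/m$, the new function $F'$ satisfies
$$
|F'(x)-F(x)|\le C(p)(N/m)^bF(x)\qquad\text{for all } x.
$$
The values of $m$ decrease at least geometrically and exceed $m_*$. So the failure probabilities sum to at most $3/m_*\le1/(10N)$. If $C_1$ is large enough, the relative errors sum to at most $\ep/2$, and the final function lies between $1-\ep$ and $1+\ep$ times the initial one.

Every remaining row is a positive multiple of an original row. This gives \eqref{MZ} with at most $m_*$ points. There are $O(\log M)$ rounds, each taking expected time $C(p)M^{O(1)}$.
\end{proof}

\begin{Corollary}\label{Cz}
The following objects can be found in randomized polynomial time, with success probability at least $9/10$.
\begin{enumerate}
\item[(i)] Given a zonotope $Z=\sum_{j=1}^M[-v_j,v_j]\subset\mathbb R^N$, a zonotope $Z'$ generated by at most $C\ep^{-C}N$ multiples of the $v_j$, with $(1-\ep)Z\subset Z'\subset(1+\ep)Z$.
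\item[(ii)] Given $0<p<2$, an $M\times N$ matrix $A$ and a vector $y$, a weighted set of at most $C(p)\ep^{-C(p)}N$ rows that preserves $\sum_j|(Ax-y)_j|^p$ within a factor $1\pm\ep$ for all $x$.
\end{enumerate}
\end{Corollary}

\begin{proof}
For (i), apply Theorem \ref{T2} with $p=1$ to the support function $\sum_j|\langle v_j,x\rangle|$. For (ii), apply it to the span of $y$ and the columns of $A$.
\end{proof}

\begin{Remark}\label{Rlim}
\rm We have not optimized the exponent $b$, and we do not obtain the dependence $\ep^{-2}$ of \cite{DK2}. Iterating Theorem \ref{T1} with equal weights would require Condition E to persist on the chosen half, which Lemma \ref{Main} does not guarantee. Finally, a deterministic version of Theorem \ref{T2} for $p=1$, applied to the embedding of Indyk \cite{In}, would give a deterministic construction of an almost isometric copy of $\ell_2^N$ in $\ell_1^{O(N)}$. As far as we know, that problem is open.
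\end{Remark}

\end{document}
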